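\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Poisson statistics for the kicked rotor]{Poisson statistics for the quantum kicked rotor with a typical analytic kick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
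The Floquet operator of the kicked rotor is a unitary matrix whose phases are generated by the skew-shift. We show that for every irrational period its quasi-energies obey Poisson statistics, in probability with respect to the quasi-momentum and the kick. The kick is analytic, of any strength, and as close as one wishes to any prescribed analytic function.

The proof combines localization at every irrational period, obtained by making the quasi-momentum complex, with a study of the second variation of the eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local eigenvalue statistics of the unitary operators
\be
 U_{V,x} = e(\omega X^2 + xX)\, e(V), \qquad e(t)=\E^{2\pi\I t},
\ee
where $\omega$ is a fixed irrational number, $x\in\T=\R/\Z$, and $V:\T\to\R$ is real analytic. We identify $\ell^2(\Z)$ with $L^2(\T)$ by $\delta_n\leftrightarrow e(nq)$, we set $X\delta_n=n\delta_n$, and $V$ acts by multiplication on $L^2(\T)$. This is the Floquet operator of the quantum kicked rotor \cite{ccif} with period $\omega$, quasi-momentum $x$, and kick $V$, in suitable units. With $S\delta_n=\delta_{n+1}$ one has
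\be\label{eq:cov}
 S^{-m} e(y) U_{V,x} S^m = e(y')U_{V,x'},\quad
 (x',y')=T^m(x,y)=(x+2m\omega,\,y+mx+m^2\omega).
\ee
The map $T$ is the skew-shift on $\T^2$, which is uniquely ergodic.

The starting point is Kr\"uger's study \cite{kr} of the Verblunsky coefficients $\lambda e(\omega n^k)$. After a diagonal conjugation, their extended CMV matrix is a polynomial phase of degree $k-1$ times a fixed five-diagonal unitary. So the case $k=3$ is a kicked rotor with a five-diagonal kick. Kr\"uger proved that $k=2$ leads to the statistics of an irrational rotation, and found Poisson statistics numerically for $k\geq3$. For the rotor itself, Poisson statistics have been expected since \cite{ffgp}, see also \cite{iz}.

To approach this question, we first need localization without any smallness assumption on the kick.

\begin{theorem}\label{thm:loc}
Let $\omega$ be irrational and $V$ real analytic. For almost every $x$, the operator $U_{V,x}$ has pure point spectrum with exponentially decaying eigenfunctions, and $\sup_{t\in\Z}\|XU_{V,x}^t\delta_m\|<\infty$ for every $m$.
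\end{theorem}

Localization was predicted in \cite{ccif,fgp}. Bourgain \cite{b} proved it for small kicks and typical periods, see also Section~8 of \cite{j}. Shi and Wen \cite{sw} treat all couplings and almost all periods for the related nearest neighbor model with tangent potential, and Cedzich and Werner \cite{cw} treat the CMV matrices with $k=2$. In these two models the Lyapunov exponent can be computed. For a general kick there is no finite transfer matrix and no such formula. Instead, we exclude ballistic motion by continuing $x$ into the upper half plane.

\bigskip

We now turn to the statistics. Let $V_N$ be the compression of $V$ to $\ell^2(\{0,\dots,N-1\})$, and let $e(\theta_1),\dots,e(\theta_N)$ be the eigenvalues of the unitary $N\times N$ matrix
\[
 U^N_{V,x}=e(\omega X^2+xX)\,e(V_N).
\]
Denote by $g_1,\dots,g_N$ the gaps between neighboring $\theta_j$ on $\T$. For continuous and compactly supported $f\geq0$, we use the Laplace functional of \cite{kr},
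\[
 \mathfrak{L}_N(f)=\int_\T \exp\Big(-\sum_{j=1}^N f\big(N(\theta_j+y)\big)\Big)dy,
\]
where $\theta_j+y$ is represented in $[-\frac12,\frac12)$.

Typical kicks are defined as follows. Fix any real analytic $V_0$, for example $\kappa\cos 2\pi q$ with arbitrary $\kappa$. Fix any numbers $0<\eps_m\leq C\E^{-cm}$, and let
\be\label{eq:kick}
 V(q)=V_0(q)+\sum_{m\geq1}\eps_m\,(a_m\cos2\pi mq+b_m\sin2\pi mq)
\ee
with $a_m,b_m$ independent and uniform in $[-1,1]$. Let $x$ be independent and uniform in $\T$. The main result is

\begin{theorem}\label{thm:main}
Let $\omega$ be irrational. For every continuous, compactly supported $f\geq0$ and every $s>0$,
\[
 \mathfrak{L}_N(f)\to\exp\Big(-\int_\R(1-\E^{-f(u)})\,du\Big),
 \qquad \frac1N\#\{j:\ Ng_j>s\}\to\E^{-s}
\]
in probability as $N\to\infty$.
\end{theorem}

There is no Diophantine condition, and one obtains the full Poisson process rather than finitely many correlations. The $\eps_m$ may decay as fast as one likes. So the number of parameters that affect the spectrum on the scale $1/N$ may grow arbitrarily slowly.

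The classical proofs of Poisson statistics \cite{mol,min,st} split the system into independent pieces. Here the kick is translation invariant, so every piece depends on the same parameters. Other results with a function as parameter rely on its roughness. This is the case for the Poisson law of Sinai and Major for lattice points near random curves \cite{sin,maj}, and for the Minami type estimates in \cite{chu}. For constant $V$, the eigenphases are a translate of $\omega n^2+xn$. For sequences of this kind one knows low order correlations for typical parameters \cite{rs,zel,lrt}, and Poisson statistics along subsequences for special well approximable $\omega$ \cite{rsz}. We know of no earlier proof of Poisson statistics for a kicked rotor with quadratic phases.

\begin{remark}
Some condition on $\omega$ is needed. For $\omega=0$ and Diophantine $x$, solving a cohomological equation conjugates $U_{V,x}$ to $e(xX+\int V)$. The eigenvalues then form an orbit of a rotation, as for $k=2$ in \cite{kr}.

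The proof uses that \eqref{eq:kick} has infinitely many parameters. It does not give Poisson statistics for the unperturbed kick $\kappa\cos2\pi q$, nor for the coefficients $\lambda e(\omega n^3)$ themselves. Neither theorem covers a prescribed value of $x$.
\end{remark}

The idea behind Theorem~\ref{thm:main} is the following. Replacing $V$ by $V+h/N$ hardly changes the law of the kick, but it moves the rescaled eigenvalue with eigenfunction $\psi$ by $\int h|\psi|^2dq$. If the densities $|\psi|^2$ belonging to nearby eigenvalues are linearly independent, these eigenvalues can be moved independently, and this forces a Poisson limit. Invariance arguments of this kind are familiar from line processes, where they can fail because of exceptional configurations \cite{kal}. The difficulty here is similar: tuples of nearby eigenvalues are exceptional among all tuples. So we prove linear independence for all tuples that are merely pairwise typical.

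The paper is organized as follows. Section~\ref{sec:green} collects properties of Green's functions. Section~\ref{sec:ball} rules out ballistic motion, and Section~\ref{sec:loc} deduces Theorem~\ref{thm:loc}. Section~\ref{sec:stat} reduces Theorem~\ref{thm:main} to the linear independence, which is proven in Section~\ref{sec:indep}. Appendix~\ref{sec:skew} contains two equidistribution statements for $T$.

\section{Restrictions to intervals}\label{sec:green}

Until the end of Section~\ref{sec:loc} the kick is fixed, we write $U=U_x$, and constants may depend on $V$ and $\omega$. Choose $\mu>0$ such that $|U(n,m)|\leq C\E^{-4\mu|n-m|}$, and set $W_a=\E^{-\mu|X-a|}$. Inner products are linear in the second entry. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $|t|_\T$ is the distance from $t$ to $\Z$.

For an interval $I=[a,b)$ of integers, let $\chi_I$ be the projection onto $\ell^2(I)$ and $U_I=\chi_IU\chi_I$. The Green's function is
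\[
 G_I(x,y)=(1-e(y)U_{I})^{-1}\quad\text{on }\ell^2(I),
\]
extended by zero. For each $x$ it exists for all but finitely many $y$. Where it does not exist, we set $\|G_I\|=\infty$.

\begin{lemma}\label{lem:kol}
We have $\int_\T\|W_pG_IW_{p'}\|^{1/2}dy\leq C$ uniformly in $x,I,p,p'$.
\end{lemma}

\begin{proof}
Since $U_I$ is a contraction, $F(z)=\spr{\phi}{(1-zU_I)^{-1}\phi}$ has positive real part in the unit disk. Thus $|F|^{1/2}\leq\sqrt2\re F^{1/2}$, and the mean of $|F|^{1/2}$ over the circle is at most $\sqrt2\|\phi\|$. Polarization gives $\int|G_I(n,m)|^{1/2}dy\leq C$. Now sum over $n$ and $m$ with the weights.
\end{proof}

\begin{lemma}\label{lem:phases}
For $I=[a,b)$ there are real analytic functions $\vartheta_{I,j}:\R\to\R$, $1\leq j\leq|I|$, with $a\leq\vartheta_{I,j}'\leq b$ and the following property. If $\|G_I(x,y)\|>M\geq1$, then $|y+\vartheta_{I,j}(x)|_\T\leq M^{-1/2}$ for some $j$.
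\end{lemma}

\begin{proof}
Write $\chi_Ie(V)\chi_I=YA$ on $\ell^2(I)$ with $Y$ unitary and $0\leq A\leq1$. Let $e(\vartheta_{I,j}(x))$ be the eigenvalues of the unitary matrix $e(\omega X^2+xX)Y$. They can be chosen analytic by Rellich's theorem, and $\vartheta_{I,j}'$ is an expectation value of $X$.

Suppose $\|\phi\|=1$ and $\|(1-e(y)U_I)\phi\|<1/M$. Then $\|A\phi\|>1-1/M$, so $\|(1-A)\phi\|^2\leq1-\|A\phi\|^2<2/M$. Hence $|1-e(y+\vartheta_{I,j}(x))|\leq3M^{-1/2}$ for some $j$.
\end{proof}

We will combine this with an elementary fact. If the difference quotients of $\pm\vartheta$ on an interval $A$ lie in $[m,10m]$, then
\be\label{eq:steep}
 |\{x\in A:\ |\vartheta(x)|_\T\leq\delta\}|\leq C\delta\,(|A|+1/m).
\ee

Propagation from one end of $I=[a,b)$ to the other is measured by
\[
 g_I=\max\{\|W_aG_IW_b\|,\ \|W_bG_IW_a\|,\ \E^{-\mu|I|}\}.
\]
By \eqref{eq:cov}, $g_{I+m}=g_I\circ T^m$.

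\begin{lemma}\label{lem:sub}
Let $I_1=[a,b)$, $I_2=[b,c)$, and $I=I_1\cup I_2$. Then $g_I\leq M_{I_1,I_2}\,g_{I_1}g_{I_2}$, where
\[
 M_{I_1,I_2}=C\big(1+\|W_bG_IW_b\|+\|W_bG_{I_1}W_b\|+\|W_bG_{I_2}W_b\|\big)^3\geq1 .
\]
\end{lemma}

\begin{proof}
Let $G_0=G_{I_1}+G_{I_2}$ and $Z=e(y)(U_I-U_{I_1}-U_{I_2})$. Then $\|W_b^{-1}ZW_b^{-1}\|\leq C$ and
\be\label{eq:res}
 G_I=G_0+G_IZG_0=G_0+G_0(Z+ZG_IZ)G_0.
\ee
Denote the bracket in $M_{I_1,I_2}$ by $m_0$. On $I_2$ we have $W_a=\E^{-\mu|I_1|}W_b$, and on $I_1$ we have $W_c=\E^{-\mu|I_2|}W_b$. Therefore
\[
 \|W_bG_0W_a\|\leq m_0g_{I_1},\quad \|W_cG_0W_b\|\leq m_0g_{I_2},\quad \|W_cG_0W_a\|\leq2g_{I_1}g_{I_2}.
\]
Inserting this in \eqref{eq:res} bounds $\|W_cG_IW_a\|$. The other direction is the same.
\end{proof}

\section{Complex quasi-momentum and absence of ballistic motion}\label{sec:ball}

Call a bounded measurable family of operators $A(x,y)$ covariant if $S^{-1}AS=A\circ T$. On such families, $\tau(A)=\int_{\T^2}\spr{\delta_0}{A\delta_0}$ is a trace. The family $e(y)U_x$ is covariant, and so are
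\[
 J=U^*XU-X=V',\qquad J_t=\frac1t(U^{-t}XU^t-X).
\]
For $t>0$, $J_t$ is the average of $U^{-j}JU^j$ over $0\leq j<t$. For $t<0$, it is the average over $t\leq j<0$.

\begin{theorem}\label{thm:ball}
We have $\tau(J_t^2)\to0$ as $t\to\infty$.
\end{theorem}

Let $Q_a=\chi_{[a,\infty)}$, $Q=Q_0$, $Q^\perp=1-Q$, and $W=W_0$. We call $\psi\neq0$ \emph{passing} if
\[
 \sum_{t\in\Z}\|WU^t\psi\|^2<\infty,\qquad
 \lim_{t\to-\infty}\|QU^t\psi\|=\lim_{t\to+\infty}\|Q^\perp U^t\psi\|=0.
\]

\begin{proposition}\label{prop:pass}
For almost every $x$, the operator $U_x$ has no passing vector.
\end{proposition}

For $\im x>0$, the factor $e(xX)$ damps on the right half-line and amplifies on the left. So we run time forward on the right and backward on the left, which is a Potapov--Ginzburg transform. Then we use subharmonicity in the manner of Herman \cite{her}.

\begin{proof}
Let $A=QU_0Q$, $B=QU_0Q^\perp$, and $D=Q^\perp U_0Q^\perp$. Split $V=V_-+V_+$ into negative and nonnegative frequencies. Then $Qe(V)Q=(Qe(V_-)Q)(Qe(V_+)Q)$ is invertible on the range of $Q$, and so is $A$. Since $AA^*+BB^*=Q$, we get
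\be\label{eq:B}
 \|B+B^*\|=\|B\|<1.
\ee

\emph{An a priori estimate.} Let $Y=2X+1$. For $|z|=1$, $|w|\leq1$, and $0<r<1$, put
\[
 \mathcal{C}=(zA+\bar zD^*)w^{|Y|},\qquad R=(1+W^2-r\mathcal{C})^{-1},\qquad \Gamma=WRW.
\]
The contraction $\mathcal C$ is holomorphic in $|w|<1$, strongly continuous in $|w|\leq1$, and zero at $w=0$. So $\Gamma$ is holomorphic in $w$ and continuous up to the boundary in trace norm. From $\re R^{-1}\geq W^2+1-r$ we obtain
\[
 \Gamma\Gamma^*+(1-r)WRR^*W\leq\re\Gamma .
\]
Hence $\|\Gamma\|\leq1$ and $\|WR\|\leq(1-r)^{-1/2}$. Moreover, the mean of $\|\Gamma\|_2^2$ over $|w|=1$ is at most $\tr\Gamma|_{w=0}\leq\tr W^2$.

The operator $E=1+W^{-1}(B+B^*)W^{-1}$ is bounded, and
\be\label{eq:RWEW}
 1-B-B^*-r\mathcal C=R^{-1}-WEW.
\ee
At $w=0$ this is invertible by \eqref{eq:B}. So the regularized determinant $\det_2(1-\Gamma E)$ has a nonzero value at $w=0$, independent of $r$ and $z$. By Jensen's inequality, the mean of $\log|\det_2(1-\Gamma E)|$ over $|w|=1$ is at least $-C$. Carleman's inequality \cite[Section~XI.6]{ds} states that
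\[
 |{\det}_2(1-H)|\,\|(1-H)^{-1}\|\leq\exp\big(\tfrac12(1+\|H\|_2^2)\big)
\]
for Hilbert--Schmidt $H$. Let $M_r(z,w)=\|(1-\Gamma E)^{-1}\|$, which is at least $(1+\|E\|)^{-1}$. We conclude that the mean of $\log^+M_r$ over $|w|=1$ is bounded uniformly in $r$ and $z$. By Fatou's lemma,
\be\label{eq:fatou}
 \liminf_{r\to1}\int_{|z|=1}\log^+M_r(z,w)\,|dz|<\infty\quad\text{for almost every }|w|=1.
\ee
Finally, multiplying \eqref{eq:RWEW} by $WR$ shows that every $\Psi\in\ell^2(\Z)$ satisfies
\be\label{eq:apriori}
 \|W\Psi\|\leq M_r\,(1-r)^{-1/2}\,\|(1-B-B^*-r\mathcal C)\Psi\|.
\ee

\emph{Application to a passing vector.} Let $\psi$ be passing for $U_x$, and let $w=e(x/2)$, so that $wU_x=w^YU_0$. The vectors $\phi_t=w^{-YQ}(wU_x)^t\psi$ satisfy $\phi_{t+1}=w^{YQ^\perp}U_0w^{YQ}\phi_t$. Take the $Q$ component of this relation and the $Q^\perp$ component of its inverse. For $u_t=Q\phi_t+Q^\perp\phi_{t-1}$, this gives
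\[
 (1-B-B^*)u_t=Aw^{|Y|}u_{t-1}+D^*w^{|Y|}u_{t+1}.
\]
Thus $\Psi_r(z)=\sum_tr^{|t|}z^tu_t$ satisfies
\[
 (1-B-B^*-r\mathcal C)\Psi_r=(1-r^2)\Big(\sum_{t\leq0}r^{|t|}z^tAw^{|Y|}Q\phi_{t-1}+\sum_{t\geq0}r^{t}z^tD^*w^{|Y|}Q^\perp\phi_{t}\Big).
\]
By Parseval's identity and the definition of passing, the right side has norm $o((1-r)^{1/2})$ in $L^2(|dz|)$. On the other hand, $W\Psi_r$ converges in $L^2(|dz|)$ to $\sum z^tWu_t\neq0$. By \eqref{eq:apriori}, $M_r(\cdot,w)\to\infty$ in measure on a set of positive measure. So $w$ violates \eqref{eq:fatou}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
By the mean ergodic theorem in $L^2(\tau)$, $J_t$ has the same limit $J_\infty$ as $t\to+\infty$ and as $t\to-\infty$. Along a subsequence $\pm t_j$, the convergence is strong for almost every $x$. So $J_\infty$ is bounded, self-adjoint, covariant, independent of $y$, and commutes with $U$. Also $\tau(J_\infty)=\int V'=0$. Suppose that $J_\infty\neq0$. Then its spectral projection $P$ onto $(0,\infty)$ satisfies $\tau(JP)=\tau(J_\infty P)>0$.

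The operators $F_a=U^*Q_aU-Q_a$ do not depend on $x$. They obey $|F_a(n,m)|\leq C\E^{-2\mu(|n-a|+|m-a|)}$, and $\sum_aF_a=J$ entrywise. The number $c_t(x)=\tr(F_aU_x^tP_x)$ does not depend on $a$, because $Q_a-Q_{a+1}$ has rank one and $U^tP$ commutes with $U$. By \eqref{eq:cov}, the function $c_t(x)e(ty)$ is then $T$-invariant, hence constant almost everywhere. So $c_t=0$ for $t\neq0$, while
\[
 c_0=\sum_n\int(F_0P_x)(n,n)\,dx=\sum_n\int(F_{-n}P_x)(0,0)\,dx=\tau(JP)>0.
\]
Thus the complex measure $\Delta\mapsto\tr(F_0\chi_\Delta(U)P)$ is a nonzero multiple of Lebesgue measure. Consequently, for almost every $x$, the restriction of $U$ to the range of $P$ is not purely singular. Choose $\psi\neq0$ in this range whose spectral measure has a bounded density.

Then $\sum_t|\spr{\delta_n}{U^t\psi}|^2$ is bounded in $n$, so $\sum_t\|WU^t\psi\|^2<\infty$. The increments of $\|QU^t\psi\|^2$ equal $\spr{U^t\psi}{F_0U^t\psi}$ and are therefore summable. So $\|QU^t\psi\|$ has limits at $\pm\infty$. Along $\pm t_j$, the operators $t^{-1}U^{-t}XU^t=J_t+X/t$ converge to $J_\infty$ on finitely supported vectors, hence in the strong resolvent sense. Their spectral measures for $\psi$ therefore give asymptotically full mass to $(0,\infty)$. This shows that $\psi$ is passing, which contradicts Proposition~\ref{prop:pass}.
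\end{proof}

\section{Decay of the Green's function and the proof of Theorem~\ref{thm:loc}}\label{sec:loc}

The first step compares transmission with current, as in the Landauer formula.

\begin{lemma}\label{lem:cond}
We have $\int_{\T^2}\log g_{[0,\ell)}\to-\infty$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $I=[0,\ell)$ and $D=\chi_I(1+W_0^2+W_\ell^2)^{-1}$. On $\ell^2(I)$ define
\[
 G'=(1+W_0^2+W_\ell^2-e(y)U_I)^{-1}=\sum_{t\geq0}(e(y)DU)^tD,
\]
\[
 \rho=\int_\T G'W_0^2G'^*dy=\sum_{t\geq0}(DU)^tDW_0^2D(U^*D)^t .
\]
Since $DW_0^2D\leq1-(DU)(DU)^*$, we have $0\leq\rho\leq1$. Also $\rho=D(U\rho U^*+W_0^2)D$, which gives
\be\label{eq:almostinv}
 \|U\rho U^*-\rho\|_1\leq2\|(1-D)U\chi_I\|_1+\tr W_0^2\leq C.
\ee
Let $d_n=(U\rho U^*-\rho)(n,n)$. For $n\in I$, the same equation gives $d_n\geq W_\ell^2(n)\rho(n,n)-W_0^2(n)$. For $n\geq\ell$ we have $d_n\geq0$, and for $n<0$ we have $|d_n|\leq C\E^{-\mu|n|}$. Hence
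\[
 \tr(J\rho)=\sum_nnd_n\geq\ell\tr(W_\ell^2\rho)-C.
\]
By \eqref{eq:almostinv}, $\tr(J\rho)\leq\tr(J_t\rho)+Ct\leq\sqrt\ell\,\|J_t\chi_I\|_2+Ct$ for $t\geq1$. Integration over $x$ yields
\[
 \int_{\T^2}\|W_\ell G'W_0\|_2^2\leq\tau(J_t^2)^{1/2}+Ct/\ell.
\]
By Theorem~\ref{thm:ball}, $\|W_\ell G'W_0\|\to0$ in measure as $\ell\to\infty$. Exchanging the two ends gives the same for $\|W_0G'W_\ell\|$.

Consider the $2\times2$ block matrices $\Gamma=(W_pG_IW_{p'})$ and $\Gamma'=(W_pG'W_{p'})$, where $p,p'\in\{0,\ell\}$. The resolvent identity reads $(1+\Gamma)(1-\Gamma')=1$. With $\Sigma=\mathrm{diag}(1,-1)$, it follows that $[\Sigma,\Gamma]=(1+\Gamma)[\Sigma,\Gamma'](1+\Gamma)$. By Lemma~\ref{lem:kol}, $\|\Gamma\|$ is bounded in probability. So $g_I\to0$ in measure. The same lemma bounds $\int\log^+g_I$, which finishes the proof.
\end{proof}

From now on in this section, $N$ is a power of $2$. An interval is \emph{$N$-nonresonant} at $(x,y)$ if $\|G_I(x,y)\|\leq N^{14}$ for all its subintervals $I$. Put
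\[
 \Lambda_0=[-2N,2N),\qquad\Lambda_+=[5N,13N),\qquad\Lambda_-=[-13N,-5N).
\]
For $\Lambda=[a,b)$ let $\Lambda^\circ=[a+N,b-N)$. As $N$ varies, the intervals $\Lambda_\pm^\circ$ cover all large $|n|$. Finally, let $\|\phi\|_\pm=\|(1+|X|)^{\pm15}\phi\|$.

\begin{proposition}\label{prop:ldt}
There are $\gamma>0$ and an almost everywhere finite measurable function $N_0(x)$ such that the following holds for $N\geq N_0(x)$ and all $y$.
\begin{enumerate}
\item If $\Lambda\in\{\Lambda_0,\Lambda_\pm\}$ is $N$-nonresonant and $(1-e(y)U_x)\phi=f$ on $\Lambda$, then
\be\label{eq:interior}
 \|\chi_{\Lambda^\circ}(\phi-G_\Lambda f)\|\leq\E^{-\gamma N}\|\phi\|_-.
\ee
\item Either $\Lambda_0$ is $N$-nonresonant, or both $\Lambda_+$ and $\Lambda_-$ are.
\end{enumerate}
\end{proposition}

This follows the usual scheme of a large deviation estimate and the elimination of double resonances \cite{bg,bgs}. Transversality of eigenvalue branches is used for the second step also in \cite{sw}.

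\begin{proof}
By Lemma~\ref{lem:kol}, $\int\log M_{I_1,I_2}\,dy\leq C_0$ for all $x,I_1,I_2$. By Lemma~\ref{lem:cond}, there is a power of two $\ell_0$ such that
\[
 -4\gamma\ell_0:=\int_{\T^2}\log g_{[0,\ell_0)}+C_0<0.
\]
Note that $4\gamma\leq\mu$. Define
\[
 F_{\ell_0}=\log g_{[0,\ell_0)},\qquad F_{2\ell}=F_\ell+F_\ell\circ T^\ell+\log M_{[0,\ell),[\ell,2\ell)}.
\]
Lemma~\ref{lem:sub} gives $-\mu\ell\leq\log g_{[0,\ell)}\leq F_\ell$. The function $x\mapsto\int F_{\ell_0}dy$ is continuous, since Lemma~\ref{lem:kol} provides uniform integrability. By unique ergodicity of the rotation by $2\ell_0\omega$, we get $\sup_x\int F_\ell\,dy\leq-3\gamma\ell$ for large $\ell$.

Let $\ell$ be the power of two in $[\log^2N,2\log^2N)$. The function $\delta=\min_{I\subset[0,\ell)}\|G_I\|^{-1}$ is $C\ell$-Lipschitz on $\T^2$. By Lemma~\ref{lem:phases}, $|\{y:\delta<2\ell^{-8}\}|\leq C/\ell$ for every $x$. Set
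\[
 \eta=\min\{1,(\ell^8\delta-1)_+\},\qquad\Phi=\eta F_\ell+(1-\eta)\,14\log N.
\]
On the support of $\eta$, all Green's functions entering $F_\ell$ are bounded by $\ell^8$. So $\Phi$ and its Lipschitz constant are bounded by $\ell^C$. Moreover, $\sup_x\int\Phi\,dy\leq-3\gamma\ell+C$, and $\log g_{[0,\ell)}\leq\Phi$ whenever $[0,\ell)$ is $N$-nonresonant.

By Lemma~\ref{lem:lln} and the Borel--Cantelli lemma, for almost every $x$ and all large $N$,
\[
 \sup_y\ \frac\ell N\sum_{0\leq j<N/\ell}\Phi(T^{a+j\ell}(x,y))\leq-3\gamma\ell+C
 \qquad(a\in N\Z,\ |a|\leq13N).
\]
If $[a,a+N)$ is $N$-nonresonant, then joining its $N/\ell$ blocks by Lemma~\ref{lem:sub} costs a factor $N^C$ each time. Thus $g_{[a,a+N)}\leq\E^{-2\gamma N}$ for large $N$.

Now let $\Lambda=[a,b)$ and $\phi$ be as in (1). Then
\[
 \chi_\Lambda\phi-G_\Lambda f=e(y)G_\Lambda U(1-\chi_\Lambda)\phi=G_\Lambda(W_av_a+W_bv_b)
\]
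with $\|v_a\|,\|v_b\|\leq CN^{15}\|\phi\|_-$. Use the first identity in \eqref{eq:res}, cutting at $b-N$. Since
\[
 \|\chi_{\Lambda^\circ}G_0W_b\|\leq N^{14}\E^{-\mu N},\qquad
 \|W_{b-N}G_0W_b\|\leq g_{[b-N,b)}+N^{14}\E^{-\mu N},
\]
we get $\|\chi_{\Lambda^\circ}G_\Lambda W_b\|\leq N^C\E^{-2\gamma N}$. The same holds for $W_a$, which proves (1).

If (2) fails for some $y$, then Lemma~\ref{lem:phases} gives $|\vartheta_{I,j}(x)-\vartheta_{I',j'}(x)|_\T\leq2N^{-7}$ for some $I\subset\Lambda_\pm$ and $I'\subset\Lambda_0$. The derivative of this difference has modulus between $3N$ and $15N$. There are at most $CN^6$ choices of $I,I',j,j'$. By \eqref{eq:steep}, such $x$ form a set of measure at most $C/N$, which is summable over powers of two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $N_0(x)<\infty$, and let $e(y)U\psi=\psi$ with $0<\|\psi\|_-<\infty$. By \eqref{eq:interior}, $\Lambda_0$ is $N$-nonresonant for only finitely many $N$. So $\Lambda_\pm$ are $N$-nonresonant for all large $N$, and \eqref{eq:interior} shows that $\psi$ decays exponentially. The weight $(1+|X|)^{-15}$ is Hilbert--Schmidt, so the spectral measure of $U$ is carried by the points at which such a solution exists \cite{ber}. Hence the spectrum is pure point.

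Let $\psi_j$ be an orthonormal eigenbasis. For $N\geq N_0(x)$, $|m|<N$, and $n\in\Lambda_\pm^\circ$, Proposition~\ref{prop:ldt} gives $|\psi_j(m)\psi_j(n)|\leq CN^{15}\E^{-\gamma N}\|\psi_j\|_-^2$. Since $\sum_j\|\psi_j\|_-^2<\infty$, we see that $\sup_t|U^t(n,m)|$ decays exponentially in $n$.
\end{proof}

We will also need the reduced resolvent at an eigenvalue.

\begin{lemma}\label{lem:reduced}
Let $N_0(x)<\infty$, and let $e(\theta)$ be a simple eigenvalue of $U$ with unit eigenvector $\psi$. Let $Z=e(-\theta)U$, and let $P^\perp$ project onto $\psi^\perp$. If $\|f\|_+<\infty$, then $(1-Z)u=P^\perp f$ has a unique solution $u=R_\psi f$ in $\psi^\perp$, and $\|R_\psi f\|\leq C_\psi\|f\|_+$.
\end{lemma}

\begin{proof}
As in the previous proof, $\Lambda_\pm$ are $N$-nonresonant at $y=-\theta$ for large $N$. Summing \eqref{eq:interior} with the weights $N^{-15}$, we find a finite interval $I$ such that
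\[
 \|\phi\|_-\leq C\|(1-Z)\phi\|+C\|\chi_I\phi\|,\qquad\phi\in\ell^2(\Z).
\]
The last term can be dropped for $\phi\perp\psi$. Otherwise there are $\phi_k\perp\psi$ with $\|\phi_k\|_-=1$ and $\|(1-Z)\phi_k\|\to0$. A weak limit in the weighted space is then a nonzero solution orthogonal to $\psi$. It decays exponentially, which contradicts simplicity.

Since $Z$ is unitary, we obtain $|\spr{P^\perp f}{\phi}|\leq C\|f\|_+\|(1-Z)^*\phi\|$ for all $\phi$. The Riesz representation theorem now yields $u$.
\end{proof}

\section{Eigenvalue statistics and the proof of Theorem~\ref{thm:main}}\label{sec:stat}

From now on $V$ is given by \eqref{eq:kick}. Eigenvectors have norm one, and the \emph{phase} of an eigenvector is the $\theta\in\T$ with $U\psi=e(\theta)\psi$. Trigonometric polynomials are real. The exceptional sets below are Borel sets or projections of Borel sets, so Fubini's theorem applies to them.

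Let $\psi$ and $\psi'$ be eigenvectors of $U_{V,x}$ and $U_{V+h,x'}$ with phases $\theta$ and $\theta'$. Computing $\spr{U_{V,x}\psi}{U_{V+h,x'}\psi'}$ gives
\be\label{eq:hf}
 (e(\theta'-\theta)-1)\spr{\psi}{\psi'}=\spr{\psi}{(e(h)-1)\psi'}\qquad\text{if }x'=x,
\ee
and in general
\be\label{eq:lip}
 |\theta'-\theta|_\T\,|\spr{\psi}{\psi'}|\leq2\big(\|h\|_\infty+|x'-x|_\T\|X\psi\|\big).
\ee

Let $\mathcal D_k$ be the compact set of unit vectors with $|\psi(n)|\leq k\E^{-|n|/k}$. For each $k$, cover $\mathcal D_k$ by finitely many closed subsets of diameter at most $\frac12$, and cover $\T$ by finitely many short arcs. The product of such an arc and such a subset is called a \emph{branch}. By \eqref{eq:lip}, for each $V$ and each branch there is a function $\vartheta:\T\to\R$ such that every eigenvector $\psi$ of $U_{V,x}$ with $(x,\psi)$ in the branch has phase $\vartheta(x)$. Its Lipschitz constant depends only on $k$.

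Call $(V,x)$ \emph{good} if $N_0(x)<\infty$ for this $V$ and all eigenvalues of $U_{V,x}$ are simple.

\begin{lemma}
Almost every $(V,x)$ is good.
\end{lemma}

\begin{proof}
Let $\psi_1\perp\psi_2$ be exponentially decaying eigenvectors with the same phase. They are analytic on $\T$, so $\bar\psi_1\psi_2\not\equiv0$. Thus $\spr{\psi_1}{h\psi_2}\neq0$ for one of the sines or cosines $h$ in \eqref{eq:kick}. It suffices to show that, for fixed $x$, only countably many points of a line $V+sh$ admit such a pair.

Otherwise, by separability, some such triple $(s,\psi_1,\psi_2)$ is a limit of others $(s',\psi_1',\psi_2')$ with $s'\neq s$. By \eqref{eq:lip} for $\psi_2,\psi_2'$, we have $\theta'-\theta=O(s'-s)$. In \eqref{eq:hf} for $\psi_1,\psi_2'$, the left side is then $o(s'-s)$. The right side is $2\pi\I(s'-s)(\spr{\psi_1}{h\psi_2}+o(1))$, a contradiction.
\end{proof}

The next theorem is the key input. Its proof occupies Section~\ref{sec:indep}.

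\begin{theorem}\label{thm:indep}
There is a set $\mathcal S$ of triples $(V,x,x')$, of full product measure, with the following property. Let $r\geq2$, let $(V,x_i,x_j)\in\mathcal S$ for all $1\leq i\neq j\leq r$, and let $\psi_i$ be any eigenvector of $U_{V,x_i}$. Then the functions $|\psi_1|^2,\dots,|\psi_r|^2$ on $\T$ are linearly independent.
\end{theorem}

Call a unit vector \emph{centered} if $\psi(0)>0$ and $0$ is the first site at which $|\psi(n)|$ is maximal. Put $x_n=x+2n\omega$. For good $(V,x)$, an eigenbasis of $U_{V,x}$ is formed by the vectors $S^n\psi$, where $n\in\Z$ and $\psi$ is a centered eigenvector of $U_{V,x_n}$. For Borel sets $B\subset\ell^2(\Z)$ define
\[
 \nu_V(B)=\int_\T\#\{\text{centered eigenvectors of }U_{V,x}\text{ in }B\}\,dx.
\]
Integrating Parseval's identity for $\delta_0$ over $x$ shows that $\nu_V$ is almost surely a probability measure. Fix $\eps>0$. Choose a compact set $\mathcal K$ of centered vectors, contained in some $\mathcal D_k$, with $\EE\nu_V(\mathcal K)\geq1-\eps$. The number of eigenvectors in $\mathcal K$ is bounded for good $(V,x)$. Constants may now depend on $\mathcal K$.

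Let $y$ be an independent uniform variable in $[0,1]$, and regard $V+y$ as the kick. For each $0\leq n<N$ and each eigenvector $\psi\in\mathcal K$ of $U_{V,x_n}$, let $\theta\in[-\frac12,\frac12)$ be the phase of $S^n\psi$ for $e(y)U_{V,x}$. The points $(N\theta,x_n,\psi)$ form a point process $\Pi_N$ on $\R\times\T\times\mathcal K$. We denote the first coordinate by $u$. Since $y$ is uniform, $u$ has intensity $\EE\nu_V(\mathcal K)\,du$ on $[-N/2,N/2)$.

Hence the laws of $(V,\Pi_N)$ are tight. Let $(V,\Pi)$ be any subsequential limit. Being an eigenvector is a closed condition. So for every point $(u,x',\psi)$ of $\Pi$, the vector $\psi$ is an eigenvector of $U_{V,x'}$.

\begin{lemma}\label{lem:pairs}
The $u$-intensity of $\Pi$ is $\EE\nu_V(\mathcal K)\,du$. Almost surely, the densities $|\psi|^2$ of any finitely many distinct points of $\Pi$ are linearly independent.
\end{lemma}

\begin{proof}
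Fix $V$, a bounded interval $I$, and arcs $A,A'$. We estimate the expected number of ordered pairs of distinct points of $\Pi_N$ in $I\times A\times\mathcal K$ and $I\times A'\times\mathcal K$. Let $n,n'$ be their indices, and let $\vartheta,\tilde\vartheta$ be the functions of their branches. Such a pair requires
\[
 |(n-n')x+(n^2-n'^2)\omega+\vartheta(x_n)-\tilde\vartheta(x_{n'})|_\T\leq|I|/N,
\]
and it confines $y$ to an arc of length $|I|/N$. If $|n-n'|$ exceeds a constant $C_1$, then by \eqref{eq:steep} its probability is at most
\[
 C|I|^2N^{-2}\big(|(A-2n\omega)\cap(A'-2n'\omega)|+|n-n'|^{-1}\big).
\]
As $\omega$ is irrational, the sum over $n,n'$ tends to $C|I|^2|A||A'|$. By \eqref{eq:cov}, the pairs with $|n-n'|\leq C_1$ contribute at most $C|I|$ times the probability that two of the finitely many phases with index in $[-C_1,C_1]$ are within $|I|/N$. By simplicity, this tends to zero.

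These bounds are uniformly bounded in $V$ and $N$. So the counting variables are bounded in $L^2$, and the intensity passes to the limit. Next, integrate the bound over open sets of kicks and take $I,A,A'$ open. By lower semicontinuity, the expected counting measure of the triples $(V,x',x'')$ coming from pairs of points of $\Pi$ is absolutely continuous with respect to the product measure. So almost surely all these triples lie in $\mathcal S$, and Theorem~\ref{thm:indep} applies.
\end{proof}

\begin{lemma}\label{lem:shear}
For every trigonometric polynomial $h$, the law of $\Pi$ is invariant under $(u,x',\psi)\mapsto(u+\spr{\psi}{h\psi},x',\psi)$.
\end{lemma}

\begin{proof}
Adding $h/N$ to $V+y$ changes its law by $O(1/N)$ in total variation. The finite set of eigenvectors of $U_{V,x}$ in $\mathcal K$ is a measurable function of $(V,x)$, and translation is continuous in measure. So there are $\delta_N\to0$ such that, with probability at least $1-\delta_N$, the sets for $V$ and $V+h/N$ are in a bijection that moves each vector by at most $\delta_N$.

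The same holds at each $x_n$, and the failure event does not depend on $y$. So the indices at which it fails contribute $O(\delta_N)$ expected points to a bounded window, in either process. For the other points, \eqref{eq:hf} gives $N(\theta'-\theta)=\spr{\psi}{h\psi}+O(\delta_N+1/N)$.
\end{proof}

Forget the second coordinate, and let $\mathfrak m_r$ be the $r$th factorial moment measure of $\Pi$ on $\R^r\times\mathcal K^r$. That is, $\mathfrak m_r$ counts the expected number of ordered $r$-tuples of distinct points.

\begin{lemma}\label{lem:upper}
For every bounded open interval $I$, we have $\mathfrak m_r(I^r\times\mathcal K^r)\leq|I|^r$.
\end{lemma}

\begin{proof}
Fix $0<\delta<1$ and $\psi_1^0,\dots,\psi_r^0\in\mathcal K$ with linearly independent densities. Choose trigonometric polynomials with $\spr{\psi_i^0}{h_j\psi_i^0}=\delta_{ij}$. Put $V_s=V+\sum s_jh_j$ for $s\in[-\eta,\eta]^r$. By \eqref{eq:hf}, there are small neighborhoods $B_i\subset\mathcal K$ of $\psi_i^0$ such that the following holds for small $\eta$. If $\psi,\psi'\in B_i$ are eigenvectors of $U_{V_s,x}$ and $U_{V_{s'},x}$, then
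\be\label{eq:linear}
 |\theta'-\theta-(s_i'-s_i)|_\T\leq\delta|s'-s|_\infty.
\ee
Let $E_i\subset B_i$ be compact. For fixed $(V,x,y)$, we average over $s$ the number of $r$-tuples of points in $I^r\times\prod E_i$ produced by the kick $V_s+y$. Each index produces at most one point with $\psi\in E_i$.

By \eqref{eq:linear}, the set of $s$ for which given indices $n_1,\dots,n_r$ produce such a tuple has diameter at most $|I|/((1-\delta)N)$ in the maximum norm. To count the possible indices, consider the compact set
\[
 \Gamma_i=\{(x',y'):\ e(y')U_{V_s,x'}\psi=\psi\text{ for some }s\in[-\eta,\eta]^r,\ \psi\in E_i\}.
\]
The point $T^{n_i}(x,y)$ must lie within $O(1/N)$ of $\Gamma_i$. By unique ergodicity, there are at most $N(|\Gamma_i|+o(1))$ such $n_i$. By \eqref{eq:linear}, $|\Gamma_i|\leq2\eta(1+\delta)|A_i(\eta)|$, where $A_i(\eta)$ is the projection of $\Gamma_i$ to the first coordinate. So the average over $s$ is bounded for fixed $\eta$, and its upper limit as $N\to\infty$ is at most
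\[
 \Big(\frac{1+\delta}{1-\delta}\Big)^r|I|^r\prod_{i=1}^r|A_i(\eta)|.
\]
By compactness, $\lim_{\eta\to0}|A_i(\eta)|\leq\nu_V(E_i)$ almost surely.

Enlarge by $O(\eta)$ the ranges of the finitely many coefficients of $V+y$ that the $h_j$ affect. The resulting law differs from the original one by $O(\eta)$ in total variation. Up to a factor $1+O(\eta)$, each of its translates by $\sum s_jh_j$ dominates the original law. Integrate the above bound against it, and let first $N\to\infty$ and then $\eta\to0$. We find that the expected number of $r$-tuples of $\Pi_N$ in $I^r\times\prod E_i$ has upper limit at most
\[
 \Big(\frac{1+\delta}{1-\delta}\Big)^r|I|^r\,\EE\prod_{i=1}^r\nu_V(E_i).
\]

Apply this to closures of open sets and use lower semicontinuity. By regularity of measures, $\mathfrak m_r(I^r\times\cdot)\leq(\frac{1+\delta}{1-\delta})^r|I|^r\,\EE\nu_V^{\otimes r}$ in a neighborhood of $(\psi_1^0,\dots,\psi_r^0)$. By Lemma~\ref{lem:pairs}, countably many such neighborhoods carry $\mathfrak m_r$. So the inequality holds on all of $\mathcal K^r$, and we let $\delta\to0$.
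\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:upper}, $\mathfrak m_r$ is locally finite. Disintegrate it over $\mathcal K^r$. By Lemma~\ref{lem:shear}, almost every conditional measure on $\R^r$ is invariant under translation by $(\spr{\psi_i}{h\psi_i})_{i=1}^r$ for all $h$ with rational coefficients. These vectors are dense in $\R^r$ by Lemma~\ref{lem:pairs}. So the projection of $\mathfrak m_r$ to $\R^r$ is a constant $c_r$ times Lebesgue measure.

We have $c_r\leq1$ and $c_1\geq1-\eps$. Jensen's inequality for the number of points in $[0,L]$ gives $c_rL^r\geq(c_1L-r)_+^r$. Hence $(1-\eps)^r\leq c_r\leq1$. Therefore
\[
 \EE\exp\Big(-\sum_{\Pi}f(u)\Big)=\sum_{r\geq0}\frac{(-1)^rc_r}{r!}\Big(\int(1-\E^{-f})\Big)^r=\mathfrak L(f)+O(\eps),
\]
where $\mathfrak L(f)=\exp(-\int(1-\E^{-f}))$ and the constant depends only on $f$.

Next we pass to $U^N_{V,x}$. Consider the orthonormal vectors $S^n\psi$ from the definition of $\Pi_N$ with $\sqrt N\leq n\leq N-\sqrt N$. The matrices $e(sV)$, $0\leq s\leq1$, decay exponentially, uniformly in $s$ and $V$. By Duhamel's formula, the restrictions of these vectors to $[0,N)$ are orthonormal eigenvectors of $U_{V,x}^N$ up to errors $O(\E^{-c\sqrt N})$. Thus, for any $p$ of them, $U^N_{V,x}$ has at least $p$ eigenphases in the $N^{-2}$-neighborhood of their phases. By Hall's theorem, their phases can be matched injectively to eigenphases within $N^{-2}$.

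The expected number of unmatched phases in the two lists is at most $\eps N+o(N)$. After averaging over $y$, they change the Laplace functional by $O(\eps)+o(1)$. Since $\eps$ and the subsequence were arbitrary, $\EE\mathfrak L_N(f)\to\mathfrak L(f)$ for every $f$.

Let $f_1,\dots,f_p$ be translates of $f$ with disjoint supports. For large $N$ we have $\mathfrak L_N(f)=\frac1p\sum_i\mathfrak L_N(f_i)$. The Cauchy--Schwarz inequality in $y$ gives
\[
 \limsup_{N\to\infty}\EE\,\mathfrak L_N(f)^2\leq\frac1{p^2}\sum_{i,j}\mathfrak L(f_i+f_j)\leq\mathfrak L(f)^2+\frac1p .
\]
So the variance tends to zero, which proves the first claim.

Finally, $H_N(s)=\frac1N\sum_j(Ng_j-s)_+$ is the measure of the set of $y$ for which no $N(\theta_j+y)$ lies in $[0,s]$. If $f$ is supported in $[0,s]$, then $H_N(s)\leq\mathfrak L_N(f)$. If $f\geq t$ on $[0,s]$, then $\mathfrak L_N(f)\leq H_N(s)+\E^{-t}$. Hence $H_N(s)\to\E^{-s}$ in probability. The functions $H_N$ are convex, so their right derivatives converge as well. This is the second claim.
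\end{proof}

\section{The second variation: Proof of Theorem~\ref{thm:indep}}\label{sec:indep}

The density $|\psi|^2$ is the gradient of the phase with respect to $V$. We will show that the Hessians of different phases cannot cancel each other. A dimension count then excludes linear relations between the gradients.

Let $(V,x)$ be good and $\psi$ an eigenvector. For trigonometric polynomials $g,h$ put
\[
 \mathcal H_\psi(g,h)=\im\spr{g\psi}{R_\psi h\psi}.
\]
Since $Z$ in Lemma~\ref{lem:reduced} is unitary,
\be\label{eq:realpart}
 \spr{f}{R_\psi f'}+\spr{R_\psi f}{f'}=\spr{f}{P^\perp f'}.
\ee
The number $\spr{g\psi}{P^\perp h\psi}$ is real, so $\mathcal H_\psi$ is symmetric.

\begin{lemma}\label{lem:expand}
Let $\psi\in\mathcal D_k$ be as above. Let $\psi'\in\mathcal D_k$ be an eigenvector of $U_{V+h,x+\xi}$, where $h$ is a trigonometric polynomial of bounded degree. As $(h,\xi,\psi')\to(0,0,\psi)$,
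\[
 \spr{\psi'}{g\psi'}-\spr{\psi}{g\psi}=-4\pi\mathcal H_\psi(g,h)+O(|\xi|)+o(\|h\|_\infty).
\]
\end{lemma}

\begin{proof}
Let $\delta=|\xi|+\|h\|_\infty$. By \eqref{eq:lip}, $\theta'-\theta=O(\delta)$. Within $\mathcal D_k$, we have $\psi'\to\psi$ in every polynomially weighted norm. So, in the norm $\|\cdot\|_+$,
\[
 (1-Z)\psi'=\big(e(-\theta')U_{V+h,x+\xi}-Z\big)\psi'=2\pi\I Z(h-\theta'+\theta)\psi+O(|\xi|)+o(\delta).
\]
Applying $R_\psi$ gives $P^\perp\psi'=2\pi\I(R_\psi-P^\perp)h\psi+O(|\xi|)+o(\delta)$ in $\ell^2(\Z)$. The left side of the claim equals $2\re\spr{g\psi}{P^\perp\psi'}+o(\delta)$, and $\spr{g\psi}{P^\perp h\psi}$ is real.
\end{proof}

Let $h_m=2\cos2\pi mq=S^m+S^{-m}$ and $Y_\psi(m)=\mathcal H_\psi(h_m,h_m)$. This number detects resonances between $\psi$ and the eigenvectors at distance $m$. The next proof shows that it is asymptotically Cauchy distributed.

\begin{lemma}\label{lem:cauchy}
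Fix $V$ such that $(V,x)$ is good for almost every $x$, and fix a branch. Let $A$ be the set of good $x$ having an eigenvector $\psi_x$ in this branch. Then
\begin{enumerate}
\item $\sup_m|\{x\in A:\ |Y_{\psi_x}(m)|>t\}|\to0$ as $t\to\infty$;
\item $\sup_m|Y_{\psi_x}(m)|=\infty$ for almost every $x\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $\psi=\psi_x$ is unique up to a scalar, and we choose it measurably. Let $\vartheta$ be the Lipschitz function of the branch and $p_m^\pm=T^{\pm m}(x,-\vartheta(x))$. For $L$ a power of two and $p\in\T^2$, put
\[
 \varphi_L(p)=\spr{\psi}{G_{[-2L,2L)}(p)\psi}.
\]
Fix a power of two $L_0$. Consider the event that $N_0(x\pm2m\omega)\leq L_0$ and that $[-2L,2L)$ is $L$-nonresonant at $p_m^\pm$ for all powers of two $L\in[L_0,m/4]$.

By \eqref{eq:cov}, the second condition concerns $G_I(x,-\vartheta(x))$ with $I\subset\pm[m/2,3m/2]$. For large $m$, the difference quotients of $\pm(\vartheta_{I,j}-\vartheta)$ lie in $[m/4,2m]$. By Lemma~\ref{lem:phases} and \eqref{eq:steep}, the event fails on a set of measure at most
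\be\label{eq:fail}
 2|\{N_0>L_0\}|+C\sum_{L\geq L_0}L^{3}L^{-7},
\ee
which tends to zero as $L_0\to\infty$.

Suppose that the event holds, and let $L_1$ be the largest admissible $L$. The vector $v_\pm=S^{\mp m}R_\psi h_m\psi$ has norm at most $C_\psi m^{15}$. With $(x',y')=p_m^\pm$ it solves
\[
 (1-e(y')U_{V,x'})v_\pm=\psi+S^{\mp2m}\psi-\spr{\psi}{h_m\psi}S^{\mp m}\psi .
\]
On $[-2L_1,2L_1)$ the last two terms are exponentially small in $m$. So \eqref{eq:interior} and the decay of $\psi$ give $\spr{\psi}{v_\pm}=\varphi_{L_1}(p_m^\pm)+o(1)$ as $m\to\infty$. In the same way, \eqref{eq:interior} applied to $\phi=G_{[-4L,4L)}\psi$ gives $|\varphi_{2L}(p_m^\pm)-\varphi_L(p_m^\pm)|\leq C\E^{-cL}$ for $L_0\leq L<L_1$. Finally, \eqref{eq:realpart} shows that
\[
 \spr{\psi}{v_+}+\spr{\psi}{v_-}=\spr{h_m\psi}{R_\psi h_m\psi}=1+\I Y_\psi(m)+o(1).
\]
Altogether, on our event,
\be\label{eq:approxY}
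 1+\I Y_\psi(m)=\varphi_{L_0}(p_m^+)+\varphi_{L_0}(p_m^-)+O(\E^{-cL_0})+o(1).
\ee
Since $|\varphi_{L_0}(p_m^\pm)|\leq L_0^{14}$ there, (1) follows from \eqref{eq:fail}.

For (2), let $A'\subset A$ have positive measure and let $t>0$. The function $\exp(-t\varphi_{L_0}(x',y'))$ is bounded by one and continuous off a closed null set. It extends to a bounded holomorphic function of $z=e(y')$ in the disk. So its mean over $y'$ equals $\exp(-t\|\chi_{[-2L_0,2L_0)}\psi\|^2)$. By Lemma~\ref{lem:joint}, the second coordinates of $p_m^+$ and $p_m^-$ become uniform and independent of each other and of all other variables. We exponentiate \eqref{eq:approxY}, average over $m$ and $x$, and then let $L_0\to\infty$. The result is
\[
 \lim_{M\to\infty}\frac1M\sum_{m=1}^M\frac1{|A'|}\int_{A'}\E^{-\I tY_{\psi_x}(m)}dx=\E^{t}\,\E^{-2t}=\E^{-t}.
\]
If $|Y_{\psi_x}(m)|\leq C$ for all $m$ and $x\in A'$, the left side would have real part at least $1-C^2t^2/2$. This is impossible for small $t$.
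\end{proof}

\begin{lemma}\label{lem:rank}
There is a set $\mathcal S_0$ of triples $(V,x,x')$, of full measure and with $(V,x)$ and $(V,x')$ good, with the following property. Let $r\geq 2$, let $(V,x_i,x_j)\in\mathcal S_0$ for $i\neq j$, let $\psi_i$ be an eigenvector of $U_{V,x_i}$, and let $c\in\R^r\setminus\{0\}$. Then the form $\mathcal H=\sum c_i\mathcal H_{\psi_i}$ has infinite rank.
\end{lemma}

\begin{proof}
Enumerate all branches. By Lemma~\ref{lem:cauchy}(1) and dominated convergence, there are $t_l\geq1$ such that each of the first $l$ branches satisfies
\[
 \EE\sup_m|\{x\in A:\ |Y_{\psi_x}(m)|>t_l\}|\leq2^{-l}.
\]
By Lemma~\ref{lem:cauchy}(2), for almost every $(V,x)$ and every eigenvector $\psi$, there is a least $m=m_l(\psi)\geq l$ with $|Y_\psi(m)|\geq lt_l$. By the Borel--Cantelli lemma, almost every $(V,x,x')$ has the following property. For all eigenvectors $\psi$ of $U_{V,x}$ and $\psi'$ of $U_{V,x'}$, we have $|Y_{\psi'}(m_l(\psi))|\leq t_l$ for all large $l$. This defines $\mathcal S_0$.

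If, say, $c_1\neq0$, then $|\mathcal H(h_m,h_m)|\to\infty$ along $m=m_l(\psi_1)$. For fixed $m'$ we have $\mathcal H(h_m,h_{m'})\to0$ as $m\to\infty$, because $h_m\psi_i\to0$ weakly. Along a sparse subsequence, the symmetric matrix $\mathcal H(h_m,h_{m'})$ is therefore strictly diagonally dominant.
\end{proof}

The last step is a dimension count of the kind used in embedding theorems \cite{syc}.

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Fix $r$, $k$, and the space $\mathcal T$ spanned by the first $d$ sines and cosines in \eqref{eq:kick}, so that $\dim\mathcal T=2d$. Fix a coset of $\mathcal T$. Let $\mathcal Z$ be the set of all $(V,(x_i),(c_i),(\psi_i))$ with $V$ in this coset such that
\begin{itemize}
\item $(V,x_i)$ is good and $\psi_i\in\mathcal D_k$ is an eigenvector of $U_{V,x_i}$ for $1\leq i\leq r$;
\item $\sum c_i|\psi_i|^2=0$;
\item $\mathcal H=\sum c_i\mathcal H_{\psi_i}$ has rank greater than $2r$ on $\mathcal T$.
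\end{itemize}
We claim that the kicks occurring in $\mathcal Z$ form a null subset of the coset.

Let a point of $\mathcal Z$, marked by primes, tend to a given point of $\mathcal Z$, and let $h=V'-V$. Subtracting the two linear relations and using Lemma~\ref{lem:expand}, we get for $g\in\mathcal T$
\[
 \mathcal H(g,h)=O(|x'-x|+|c'-c|)+o(\|h\|_\infty).
\]
Choose $2r+1$ coordinates of $\mathcal T$ on whose span $h\mapsto\mathcal H(\cdot,h)|_{\mathcal T}$ is injective, and let $\pi$ delete them. Then there is an integer $C$ such that
\[
 \|V'-V\|_\infty\leq C\big(|\pi(V'-V)|+|x'-x|+|c'-c|\big)
\]
for all points of $\mathcal Z$ within distance $1/C$ of the given one. Split $\mathcal Z$ according to $\pi$ and $C$, and then into countably many pieces of diameter less than $1/C$. On each piece, $V$ is a Lipschitz function of $(2d-2r-1)+r+r=2d-1$ real variables. This proves the claim.

Apply Fubini's theorem and take the union over $r,k,d$. We obtain a null set of kicks, and we remove it from $\mathcal S_0$ to define $\mathcal S$. By Lemma~\ref{lem:rank}, any linear relation as in the theorem would give a point of some $\mathcal Z$. So there is none.
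\end{proof}

\appendix

\section{Averages along the skew-shift}\label{sec:skew}

\begin{lemma}\label{lem:lln}
Let $\Phi:\T^2\to\R$ be bounded by $H$ and $H$-Lipschitz, and let $\bar\Phi(x,y)=\int\Phi(x,y')dy'$. For all integers $a$, $\ell\geq1$, and $n\geq2$,
\[
 \int_\T\sup_y\Big|\frac1n\sum_{j=0}^{n-1}(\Phi-\bar\Phi)(T^{a+j\ell}(x,y))\Big|\,dx\leq CHn^{-1/8}.
\]
\end{lemma}

\begin{proof}
Write $\Phi=\sum_kc_k(x)e(ky)$. Since $\sum k^2|c_k(x)|^2\leq H^2$, the modes $|k|>n^{1/4}$ contribute at most $CHn^{-1/8}$. Each $c_k$ is bounded by $H$ and $H$-Lipschitz. Let $n_j=a+j\ell$ and $k\neq0$. Integration by parts shows that the functions $c_k(x+2n_j\omega)e(kn_jx)$ have inner products $O(H^2/(1+|j-j'|))$ in $L^2(dx)$. So the mode $k$ contributes at most $CH(n^{-1}\log n)^{1/2}$. Now sum over $0<|k|\leq n^{1/4}$.
\end{proof}

\begin{lemma}\label{lem:joint}
Let $f:\T\to\T$ be measurable, $b\in L^\infty(\T)$, and $\Phi\in C(\T^2\times\T^2)$. As $M\to\infty$,
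\[
 \frac1M\sum_{m=1}^M\int_\T b(x)\,\Phi\big(T^m(x,f(x)),T^{-m}(x,f(x))\big)dx
\]
converges to $\int_{\T^4}b(x)\,\Phi\big((x+\xi,y_+),(x-\xi,y_-)\big)\,dx\,d\xi\,dy_+\,dy_-$.
\end{lemma}

\begin{proof}
It suffices to treat a character with frequencies $(j_\pm,k_\pm)$. Its dependence on $m$ is through
\[
 e\big((k_+-k_-)mx+(k_++k_-)m^2\omega+2(j_+-j_-)m\omega\big).
\]
If $k_+\neq k_-$, the integrals tend to zero by the Riemann--Lebesgue lemma. If $k_+=k_-$, the average over $m$ tends to zero by Weyl's theorem, unless $k_\pm=0$ and $j_+=j_-$. In that remaining case both sides agree.
\end{proof}

\end{document}
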